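# The Computational Phase Transition of Sparse Linear Regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the estimation of a $k$-sparse vector $\beta\in\mathbb R^p$ from $y=X\beta+w$, where $X$ is an $n\times p$ matrix with independent Gaussian entries. LASSO is stable under small noise once $n$ exceeds about $2k\log(p/k)$, whereas about $k$ observations suffice if computation is unlimited. We give reductions that explain this gap for all polynomial-time estimators.

The main reduction is sharp in the constant. It turns any estimator that beats the LASSO threshold by a constant factor into an algorithm for sparse PCA with a negative spike whose sample size is of the information-theoretic order. Assuming that no such algorithm exists, we find the smallest risk attainable in polynomial time as $k/p\to0$, for every bounded law of the nonzero coefficients and every signal-to-noise ratio. The assumption is essentially necessary, and at low signal-to-noise ratio we derive it from the planted submatrix conjecture. A second reduction uses only the worst-case hardness of lattice problems and reaches the LASSO threshold up to a factor $\log k$.

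**Keywords:** phase transition, LASSO, noise sensitivity, average-case reduction, sparse PCA, learning with errors.

## 1. Introduction

### 1.1 Objective

Suppose that $\beta\in\mathbb R^p$ has $k$ nonzero entries and that we observe $y=X\beta+w\in\mathbb R^n$, with Gaussian design and noise. Put $\delta=n/p$ and $\epsilon=k/p$. Weng, Maleki and Zheng [28] compared the bridge estimators, which add the penalty $\lambda\|\beta\|_q^q$ to least squares, by their risk at small noise. For $1<q\le2$ the risk vanishes with the noise above $\delta=1$ and not below it. For LASSO the transition is at

$$M_1(\epsilon)=\inf_{\chi\ge0}\big\{(1-\epsilon)\mathbb E(|Z|-\chi)_+^2+\epsilon(1+\chi^2)\big\},\qquad Z\sim N(0,1),$$

and $M_1(\epsilon)\sim2\epsilon\log(1/\epsilon)$ as $\epsilon\to0$ [12]. With unlimited computation, $\delta>\epsilon$ is enough [29].

Behind any comparison of regularizers lies a question about all methods. How much of the gap between $\epsilon$ and $M_1(\epsilon)$ can be closed in polynomial time? Whether the best known algorithms are optimal in such problems is among the open questions listed in [20].

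### 1.2 Limitations of existing lower bounds and our solution

The known negative results concern particular classes of algorithms, such as convex penalties, first-order methods and low-degree polynomials. A statement about all efficient estimators has to rest on a reduction. To our knowledge, none was available for the i.i.d. Gaussian design when $\beta$ is identifiable. One difficulty is that reductions usually lose logarithmic factors, and here the whole gap is logarithmic.

Our starting point is the law of $X$ given $y$. Its rows have a mean proportional to $\beta$ and a reduced variance in the direction of $\beta$. We show that below the LASSO threshold the mean can be manufactured without knowing the support. What remains is sparse PCA with a negative spike. In dimension $d$ that problem is statistically solvable with $O(k\log(d/k))$ samples, while known efficient algorithms need about $\min(d,k^2)$. We assume only that they need more than every constant multiple of $k\log(d/k)$. This is Hypothesis N below.

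**Informal Result 1.** Assume Hypothesis N, and let the nonzero entries be $\pm1$. If $\epsilon$ is small and $\delta\le(1-\gamma)M_1(\epsilon)$, then at every positive noise level each efficient estimator has at least $1-\gamma$ times the risk of the zero estimator.

So no regularizer, convex or not, and no other efficient method improves the leading constant of the LASSO transition uniformly over signals. For a given law $G$ of the nonzero entries, the transition does depend on $G$.

**Informal Result 2.** Under the same hypothesis, the smallest efficient risk has an explicit limit as $\epsilon\to0$. This limit vanishes with the noise above the curve

$$\delta=\kappa(G)\,M_1(\epsilon),\qquad \kappa(G)=\sup_{u>0}\frac{\mathbb E[G^2\mathbf 1\{|G|\le u\}]}{u^2},$$

and not below it.

**Informal Result 3.** Let $k=p^\alpha$. An efficient estimator that is stable under small noise with $n\le(1-\gamma)\,2k\log(p/k)/\log k$ would give an efficient quantum algorithm for worst-case lattice problems.

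The reductions are unconditional. The lower bounds drawn from them are conditional on the stated hardness assumptions.

### 1.3 Organization of the paper

Section 2 defines the models and hypotheses, and Section 3 states the results. Section 4 reviews related work, and Section 5 discusses what remains open. Section 6 proves the main reduction. The other proofs are in the appendices.

## 2. The asymptotic framework

We write $\mathbf 1_S$ for the indicator vector of $S$, and $\|\cdot\|$ for the Euclidean or operator norm. Along a sequence of models of dimension $p\to\infty$, a probability is *negligible* if it is $p^{-\omega(1)}$, *overwhelming* if its complement is negligible, and *non-negligible* if it is at least $p^{-O(1)}$.

**Definition 1.** Let $G$ be a bounded random variable with $\mathbb P(G=0)=0$. In the model $\mathrm{Reg}(n,p,k,\nu,G)$, the support $S$ is a uniform $k$-subset of $[p]$, and $(\beta_i)_{i\in S}$ are independent copies of $G$. We observe a matrix $X$ with i.i.d. $N(0,1)$ entries and $y=X\beta+w$, where $w\sim N(0,\nu kI_n)$.

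Dividing by $\sqrt n$ gives the normalization of [28], with $\sigma_w^2=\nu k/n$.

**Definition 2.** In the model $\mathrm{Neg}(n,d,k,\nu)$, the set $S$ is a uniform $k$-subset of $[d]$ and the signal is $\mathbf 1_S$. We observe $n$ independent vectors with law

$$N\Big(0,\;I_d-\frac{\mathbf 1_S\mathbf 1_S^\top}{(1+\nu)k}\Big).$$

**Definition 3.** An algorithm *$\eta$-recovers* a signal $\beta$ if its output $v\ne0$ satisfies $\langle v,\beta\rangle\ge\eta\|v\|\|\beta\|$. It is *efficient* if it runs in randomized polynomial time, given a bounded number of model parameters as advice.

We treat real arithmetic, and sampling from Gaussian laws and from $G$, as exact. Note that $\|v-\beta\|^2\le(1-\eta^2)\|\beta\|^2$ implies $\eta$-recovery.

**Hypothesis N($\nu_0$).** For all $A,\eta,c>0$ there is $\rho>0$ with the following property. For each fixed positive $\nu\ge\nu_0$, no efficient algorithm $\eta$-recovers with non-negligible probability along a sequence of models $\mathrm{Neg}(n,d,k,\nu)$ with

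$$d\to\infty,\qquad d^c\le k\le\rho d,\qquad n\le Ak\log(d/k).$$

Hypothesis N means N(0). We also use a form of the planted submatrix conjecture.

**Hypothesis S.** Let $Y=\frac12\sqrt d\,uu^\top+\Xi$. Here $u=\mathbf 1_S/\sqrt k$ for a uniform $k$-subset $S$, and $\Xi$ is a GOE matrix with off-diagonal variance one. For every $\eta>0$ there is $\rho>0$ such that no efficient algorithm $\eta$-recovers $u$ with non-negligible probability along a sequence with $d^{2/3}\le k\le\rho d$.

The coefficient $1/2$ lies below $e^{-1/2}$, the threshold of message passing [18] and of low-degree polynomials [25].

## 3. Our main contributions

### 3.1 A reduction that is sharp in the constant

**Theorem 3.1.** Fix $\gamma,\eta\in(0,1)$, $c,\nu>0$, and $G$ with $|G|\le1$. Put $m_2=\mathbb EG^2$. There are constants $A,L_0$ with the following property. Consider a sequence of models $\mathrm{Reg}(n,p,k,\nu,G)$ with

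$$k\ge p^c,\qquad L:=\log(p/k)\ge L_0,\qquad n\le2(1-\gamma)(m_2+\nu)\,kL.\tag{3.1}$$

Suppose that an efficient algorithm $\eta$-recovers with non-negligible probability. Then an efficient algorithm $(\eta/4)$-recovers with non-negligible probability in a sequence of models $\mathrm{Neg}(n_*,d_*,k_*,\nu/4)$ with

$$p^{c/2}\le k_*\le d_*\le p,\qquad d_*/k_*\ge e^{\gamma L/8},\qquad n_*\le Ak_*\log(d_*/k_*).$$

If $|G|\equiv1$, then $\nu/4$ can be replaced by $\nu$, and $A,L_0$ can be chosen uniformly over $\nu\in(0,1]$.

### 3.2 Analysis of the efficient risk

Fix $G$ and $x,\nu>0$. Define

$$\Psi(u)=\mathbb E[G^2\mathbf 1\{|G|\le u\}],\qquad u(x)=\max\{u\ge0:xu^2\le\nu+\Psi(u)\},\qquad R(x)=\Psi(u(x)).$$

The maximum exists because $\Psi$ is bounded, nondecreasing and right-continuous. Take $k=\lfloor\epsilon p\rfloor$ and $n=\lfloor\delta p\rfloor$ with $\delta=2x\epsilon\log(1/\epsilon)$. Let $\mathcal R(\epsilon)$ be the infimum, over efficient estimators, of $\liminf_{p\to\infty}k^{-1}\mathbb E\|\hat\beta-\beta\|^2$.

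**Theorem 3.2.** We have $\limsup_{\epsilon\to0}\mathcal R(\epsilon)\le R(x)$. Under Hypothesis N,

$$\liminf_{\epsilon\to0}\mathcal R(\epsilon)\ge\lim_{x'\downarrow x}R(x').$$

In particular, $\mathcal R(\epsilon)\to R(x)$ for all but countably many $x$.

Three features of this result deserve comment.

1. Efficient estimators can recover the coefficients larger than $u(x)$, and gain nothing on the others.
2. If $x>\kappa(G)$, then $u(x)^2\le\nu/(x-\kappa(G))$, so $R(x)\to0$ as $\nu\to0$. If $x<\kappa(G)$, then $R(x)$ stays bounded away from zero. This is Informal Result 2.
3. We always have $\kappa(G)\le1$, with equality when $|G|$ is constant. For uniform $G$ on $[-1,1]$, $\kappa(G)=1/3$.

For coefficients of constant magnitude, the lower bound holds at fixed $\epsilon$ for all noise levels. It also covers polynomial sparsity.

**Corollary 3.3.** Let $|G|\equiv1$ and $\gamma\in(0,1)$.

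(i) Assume Hypothesis N. There is $\epsilon_0>0$ such that for $\epsilon<\epsilon_0$, $\delta\le(1-\gamma)M_1(\epsilon)$ and every $\sigma_w>0$, each efficient estimator satisfies

$$\liminf_{p\to\infty}p^{-1}\mathbb E\|\hat\beta-\beta\|^2\ge(1-\gamma)\epsilon.$$

(ii) Let $k=p^{\alpha+o(1)}$ with $0<\alpha<1$, and put $n_0=2(1+\nu)k\log(p/k)$. If $n\ge(1+\gamma)n_0$, thresholding $X^\top y$ achieves correlation tending to one. If $n\le(1-\gamma)n_0$ and Hypothesis N($\nu$) holds, then for every $\eta>0$ no efficient algorithm $\eta$-recovers with non-negligible probability.

For $G\equiv1$, exhaustive search succeeds above $2k\log(p/k)/\log(1+1/\nu)$; see [23] and Appendix A. This is smaller than $n_0$ for every $\nu$, so the obstruction in (ii) is computational.

### 3.3 The status of the hypothesis

**Theorem 3.4.** Hypothesis S implies Hypothesis N(4).

Thus, for $\nu\ge4$, the exact threshold in Corollary 3.3(ii) follows from the planted submatrix conjecture alone. The next result shows that a hypothesis like N cannot be avoided.

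**Theorem 3.5.** Fix $A,\eta,\nu,\rho,c>0$. Suppose that an efficient algorithm $\eta$-recovers with probability $d^{-O(1)}$ in $\mathrm{Neg}(n,d,k,\nu')$, uniformly over $\nu'\in[\nu,2\nu]$, $d^c\le k\le\rho d$ and $n\ge Ak\log(d/k)$. Put $\gamma=1/(2A+4)$. Then an efficient algorithm $(\eta/2)$-recovers with non-negligible probability in regression with $G\equiv1$, whenever $k\ge p^{2c}$, $L=\log(p/k)$ exceeds a constant, and $n\ge2(1-\gamma)(1+\nu)kL$.

Apart from the distinction between some and all parameter sequences, the two statements are therefore equivalent. The threshold can be improved by a constant factor exactly when negative-spike sparse PCA is efficiently solvable with $O(k\log(d/k))$ samples.

### 3.4 Results from worst-case hardness

In the decision problem $\mathrm{LWE}(\ell,q,\varsigma)$ we are given a uniform matrix $C\in\mathbb Z_q^{\ell\times p}$, with $p=\ell^{O(1)}$. We must distinguish a uniform vector in $[0,1)^p$ from $\theta^\top C/q+e\bmod1$, where $\theta\in\mathbb Z_q^\ell$ is uniform and $e\sim N(0,\varsigma^2I)$. If $q\varsigma\ge\sqrt\ell$, an efficient distinguisher yields efficient quantum algorithms for GapSVP and SIVP on all $\ell$-dimensional lattices, with approximation factor $\tilde O(\ell/\varsigma)$ [24, 21].

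**Theorem 3.6.** Let $|G|\equiv1$ and $k=p^{\alpha+o(1)}$ with $0<\alpha<1$. Let the noise be $N(0,\sigma^2I)$ with $\sigma=p^{-s}$, for a fixed $s\ge0$. Fix $\gamma\in(0,1)$ and $\eta\in(0,1]$, and suppose

$$n\le(1-\gamma)\,\eta^2\,\frac{2k\log(p/k)}{\log k}.$$

If an efficient algorithm $\eta$-recovers with non-negligible probability, then $\mathrm{LWE}(\lceil\sqrt k\rceil,q,\sigma/k)$ has an efficient distinguisher with non-negligible advantage, for every $q\le p^{O(1)}$.

Here, for $s>0$, exhaustive search recovers $\beta$ exactly once $n\ge2k/s$. The hard range extends to nearly $2k(1-\alpha)/\alpha$, which exceeds any given multiple of $k$ when $\alpha$ is small.

## 4. Related work

### 4.1 Lower bounds for classes of algorithms

Barriers in this model are known for convex penalties [8] and first-order methods [9]. Further evidence comes from the overlap gap property [13] and from low-degree polynomials [2, 1]. The upper bound in Theorem 3.2 is a direct use of state evolution [4], and sparse limits of this kind appear in [22, 26]. The new part of that theorem is the lower bound for all efficient estimators.

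### 4.2 Other reductions

Hardness of sparse regression is known for worst-case designs [30] and for correlated Gaussian designs [7, 19]. The latter two papers also start from negative-spike sparse PCA. The closest work is by Gupte, Vafa and Vaikuntanathan [17]. From lattice problems they obtain hardness for ill-conditioned designs, and for isotropic designs when the signal is not identifiable. Theorem 3.6 treats the isotropic, identifiable case.

Negative-spike conjectures are supported by low-degree bounds [3, 10, 19], mostly for detection with sign-symmetric spikes. Brennan and Bresler [5] reduce a variant of planted clique to the case of a vanishing spike, and use it for robust regression and mixtures of regressions. Hypothesis N differs from these statements: it concerns recovery of a nonnegative spike of constant strength, and it requires hardness only at much smaller sample sizes.

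Several ingredients are borrowed. The Gaussian decomposition of a regression sample into a mean shift and a negative spike is used in [5]. Our marking step is a form of the rejection kernels of [6]. Appendix C uses the lossy-matrix argument of [15], together with the passage from uniform to Gaussian entries in [16, 27].

## 5. Discussion

Three questions remain open.

First, our sharp results are of first order as $\epsilon\to0$. At fixed $\epsilon$, nonconvex message passing improves slightly on LASSO [11], and we do not determine the exact efficient curve there.

Second, we do not derive Hypothesis N for $\nu<4$ from Hypothesis S, and we do not remove the factor $\log k$ from Theorem 3.6.

Third, our results require noise. This is unavoidable for integer signals, which lattice reduction recovers from one observation when the noise is exponentially small [14].

## 6. Proof of Theorem 3.1

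### 6.1 Roadmap of the proof

Given $y$, the matrix $X$ is a negative-spike sample with a mean. After a rotation, the mean affects a single row. The proof has three steps.

1. Section 6.3 shows how to generate that row by hiding a smaller instance among columns that look like support columns. The smaller instance again has a mean, because a few support columns must be generated explicitly.
2. Section 6.4 applies this once, and obtains a binary signal with a much smaller mean.
3. Section 6.5 repeats it until the mean is exactly zero.

### 6.2 A family of Gaussian models

For $\beta\in\mathbb R^p$, $V>\|\beta\|^2$ and $m\in\mathbb R^n$, let $\mathsf N(m,V;\beta)$ be the law of an $n\times p$ matrix with independent rows, the $j$th being $N(m_j\beta,\,I-\beta\beta^\top/V)$.

**Lemma 6.1.**

(i) In regression with noise variance $V-\|\beta\|^2$, we have $y\sim N(0,VI)$, and given $y$, $X\sim\mathsf N(y/V,V;\beta)$.

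(ii) For $b>0$, $\mathsf N(m,V;b\beta)=\mathsf N(bm,V/b^2;\beta)$. Let $X\sim\mathsf N(m,V;\beta)$, let $U$ be orthogonal, let $\|Q\|\le1$, and let $\Xi$ be an independent standard Gaussian matrix. Then

$$UX\sim\mathsf N(Um,V;\beta),\qquad XQ^\top+\Xi(I-QQ^\top)^{1/2}\sim\mathsf N(m,V;Q\beta).$$

(iii) Let $X\sim\mathsf N(0,V;\beta)$, $O\subset[p]$ and $V_1=V-\|\beta_O\|^2$. Then the columns $X_O$ have law $\mathsf N(0,V;\beta_O)$. Given $X_O$, the other columns have law $\mathsf N(-X_O\beta_O/V_1,V_1;\beta_{O^c})$.

(iv) The density of $N(0,I-\beta\beta^\top/V)$ is at most $(1-\|\beta\|^2/V)^{-1/2}$ times that of $N(0,I)$.

*Proof.* Parts (i)–(iii) follow by computing Gaussian means and covariances. For (iii), use $(I-\beta_O\beta_O^\top/V)^{-1}\beta_O=(V/V_1)\beta_O$. The density ratio in (iv) is the stated constant times $\exp\{-\langle x,\beta\rangle^2/(2(V-\|\beta\|^2))\}$. ∎

Let $\mathcal M(m,V)$ be the experiment in which $\beta$ is drawn as in Definition 1 and $X\sim\mathsf N(m,V;\beta)$. We use it only for events on which $\|\beta\|^2<V$. We call it *binary* if $G\equiv1$. The model Neg is the binary experiment $\mathcal M(0,(1+\nu)k)$. By (ii), with $Q$ a multiple of the identity, a sample from Neg can be turned into one with any larger $\nu$.

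### 6.3 Removing the mean

Fix $\bar\mu\ge\mu:=\|m\|$, $t>0$, $W>0$, $h\in[0,1/2]$, and positive integers $B$ and $k'\le d$. Put

$$q=\mathbb P(|Z|>t),\qquad\Lambda=\bar\mu^2/2+\bar\mu t.$$

Consider the following *labeling experiment*.

1. Draw $S$ and independent copies $G_1,\dots,G_p$ of $G$. Put $\beta_i=G_i\mathbf 1\{i\in S\}$, and draw $z\sim N(\mu\beta,I)$.
2. Mark $i\in S$ if $|z_i-\mu G_i|\le t$. Mark each $i\notin S$, independently, with probability
$$\exp\big(\mu G_iz_i-\mu^2G_i^2/2-\Lambda\big)\,\mathbf 1\{|z_i-\mu G_i|\le t\}.$$
This is at most one because $|G_i|\le1$.
3. Split the marked coordinates in $S$ at random into bundles of size $B$, ignoring the remainder. Do the same outside $S$. Call a bundle $b$ *admissible* if $\sum_{i\in b}G_i^2\in[(1-h)W^2,W^2]$.
4. Choose at random $k'$ admissible bundles in $S$ and $d-k'$ outside $S$, and abort if there are too few. List the chosen bundles in uniformly random order as $b_1,\dots,b_d$.

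A coordinate is marked with probability $1-q$ if it is in $S$, and with probability $(1-q)e^{-\Lambda}$ otherwise. In both cases, given that it is marked, $G_i$ has the law of $G$, and $z_i-\mu G_i$ is an independent standard normal variable conditioned to lie in $[-t,t]$.

Let $\xi$ be the probability of aborting. Let $S'\subset[d]$ index the bundles inside $S$, and put $O=S\setminus\bigcup_lb_l$. Let $\Gamma$ be the $p\times d$ matrix whose $l$th column is $(G_i\mathbf 1\{i\in b_l\})_i$. Extending $\beta_O$ by zeros, we have

$$\beta=\beta_O+\Gamma\mathbf 1_{S'},\quad|O|=k-Bk',\quad\|\Gamma\|\le W,\quad\|\Gamma\mathbf 1_{S'}\|^2\ge(1-h)W^2k'.\tag{6.1}$$

**Lemma 6.2.** Let $a>0$ and suppose $V':=(1-h)k'+a/W^2>k'$. There is an efficient simulator that works as follows. Unless it aborts, it first draws $O,\beta_O,\Gamma$ and a vector $m'\in\mathbb R^{n-1}$. It then receives an $(n-1)\times d$ sample from the binary experiment $\mathcal M(m',V')$, with unknown support $S'$ of size $k'$, and outputs a matrix $X$.

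Define $\beta$ by (6.1). For every event $E\subset\{\|\beta\|^2\le V-a\}$ determined by $(X,\beta)$,

$$\mathbb P_{\mathcal M(m,V)}(E)\le(V/a)^{1/2}\big(\mathbb P_{\rm sim}(E)+\xi\big).\tag{6.2}$$

Moreover, the probability that $\|m'\|^2>2n|O|/(WV')^2$ is at most $e^{-n/7}$.

*Proof.* By Lemma 6.1(ii) we may rotate so that $m=\mu e_1$. The first row is then $N(\mu\beta,I-\beta\beta^\top/V)$. Given $\beta$, the other rows form an independent matrix $\tilde X\sim\mathsf N(0,V;\beta)$. Replace the first row by $z\sim N(\mu\beta,I)$, and call the result the *ideal* model. By Lemma 6.1(iv), the probability of $E$ is at most $(V/a)^{1/2}$ times its ideal probability. It remains to simulate the ideal model.

Run the labeling experiment, and let $\mathcal T=(z,(G_i)_i,(b_l)_l,O)$. We claim that, given no abort, $S'$ is a uniform $k'$-subset of $[d]$ independent of $\mathcal T$.

To see this, condition on $S$, the marks, the bundles, their admissibility and the final list. The blocks $(G_i,z_i)_{i\in b_l}$ are then i.i.d. over $l$, because marked coordinates have the same law inside and outside $S$. They are independent of the data on the remaining coordinates, whose law depends only on the status of those coordinates. Finally, the combinatorial data have a law invariant under permuting $[p]$ and under reordering the list. A permutation that exchanges listed bundles, followed by the inverse reordering, fixes the list and the remaining coordinates and permutes $S'$. This proves the claim.

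The simulator therefore keeps $\mathcal T$, discards its own $S'$, and uses the unknown support of the input in its place. The joint law of $(\mathcal T,\beta)$ is unchanged.

Next put $V_1=V-\|\beta_O\|^2$, and abort if $V_1<W^2V'$. This does not happen on $E$, since there

$$V_1\ge a+\|\Gamma\mathbf 1_{S'}\|^2\ge W^2V'.$$

Draw $\tilde X_O\sim\mathsf N(0,V;\beta_O)$, and set

$$b=\sqrt{V_1/V'}\ge W,\qquad m_1=-\tilde X_O\beta_O/V_1,\qquad m'=b\,m_1.$$

Apply Lemma 6.1(ii) to the input, with $Q$ equal to the rows of $\Gamma/b$ outside $O$. The result has law

$$\mathsf N(m',V';\beta_{O^c}/b)=\mathsf N(m_1,V_1;\beta_{O^c}).$$

By Lemma 6.1(iii), this is the correct conditional law of $\tilde X_{O^c}$. The simulator stacks $z$ on $\tilde X$ and undoes the rotation. On $E$, it reproduces the ideal model unless the labeling aborts, which gives (6.2).

Finally, $\|m'\|^2=\|\tilde X_O\beta_O\|^2/(V_1V')$. The entries of $\tilde X_O\beta_O$ are independent centered Gaussians of variance at most $|O|$. The last assertion follows from the $\chi^2$ tail bound. ∎

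The event $E$ may also depend on the independent random bits of an estimator, since we can average (6.2) over them.

### 6.4 From regression to a binary model with a small mean

Put $a=\nu k$. Extra observations can be ignored, so we take $n$ as large as (3.1) allows. Then $n\ge2k$ for large $L_0$.

*Fixing the variance of $y$.* Let $E_0$ be the event that the estimator $\eta$-recovers and $|\|\beta\|^2-m_2k|\le k^{2/3}$. By Hoeffding's inequality, $E_0$ has non-negligible probability.

For each $\beta$, choose $V\in(a/n)\mathbb Z$ with $a\le V-\|\beta\|^2\le a(1+1/n)$. The density of $N(0,aI_n)$ is at most twice that of $N(0,(V-\|\beta\|^2)I_n)$, and only polynomially many values of $V$ occur. By Lemma 6.1(i), there is therefore a deterministic $V=(m_2+\nu+o(1))k$ such that

$$E=E_0\cap\{\|\beta\|^2\le V-a\}$$

has non-negligible probability when $y\sim N(0,VI)$ and $X$ comes from $\mathcal M(y/V,V)$. By (3.1), with overwhelming probability,

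$$\|y/V\|^2\le\bar\mu^2:=(2-\gamma)L.$$

*Choice of parameters.* Set

$$h=\frac{\min(\nu,1)}4,\quad W^2=\Big(1+\frac h2\Big)Bm_2,\quad\omega=\frac{m_2}{B}\min\Big\{\frac{\eta^2}{96},\frac{\gamma}{3072(m_2+\nu)}\Big\}.$$

A bundle is inadmissible with probability at most $2e^{-Bh^2m_2^2/2}$. Fix $B$ so large that this is at most $\omega/2$. If $|G|\equiv1$, take instead $h=0$ and $B=W=1$, so that every bundle is admissible. Put

$$t=\gamma\sqrt L/8,\qquad k'=\lfloor(1-2\omega)k/B\rfloor,\qquad d=\lceil k'e^{\gamma L/4}\rceil.$$

Then $k'\ge k/(2B)$ and $|O|\le3\omega k$. Since $W^2\le2B$, we have $V'-k'\ge\nu k'/4$. When $|G|\equiv1$, we have $V'-k'\ge\nu k'$.

*The labeling rarely aborts.* For large $L_0$ we have $q\le\omega/2$. So the expected number of admissible bundles in $S$ is at least $(1-\omega)k/B-1$.

Also $\Lambda\le(1-\gamma/2)L+\gamma L/5=L-0.3\gamma L$. So the expected number of admissible bundles outside $S$ is at least $ke^{0.3\gamma L}/(8B)$, which exceeds $2d$ for large $L_0$. Chernoff bounds for the marks, and then for admissibility, show that $\xi$ is negligible.

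*The new instance.* Put $L'=\log(d/k')\ge\gamma L/4$. By Lemma 6.2, with overwhelming probability,

$$\|m'\|^2\le\frac{6\omega nk}{W^2k'^2}\le\frac{48\,\omega B(m_2+\nu)}{m_2}L\le\frac{L'}{16}.\tag{6.3}$$

Furthermore $n\le A_0k'L'$, where $A_0=16B(1+\nu)/\gamma$.

Let $v$ be the output of the estimator. On $E$ we have $\|\beta_O\|\le\sqrt{3\omega k}\le\eta\|\beta\|/4$. Hence (6.1) gives

$$\langle\Gamma^\top v,\mathbf 1_{S'}\rangle\ge\tfrac34\eta\|v\|\|\beta\|\ge\tfrac34\eta\sqrt{1-h}\,\|\Gamma^\top v\|\sqrt{k'}\ge\tfrac\eta2\|\Gamma^\top v\|\sqrt{k'}.\tag{6.4}$$

So $\Gamma^\top v$ achieves $(\eta/2)$-recovery in the binary experiment.

### 6.5 From a small mean to zero mean

**Lemma 6.3.** For all $A_0,\eta>0$ there is $L_1$ with the following property. Consider binary experiments $\mathcal M(m,k+a)$ in dimension $p$ with

$$k\ge p^{\Omega(1)},\quad a=\Omega(k),\quad L=\log(p/k)\ge L_1,\quad k\le n\le A_0kL,\quad\|m\|^2\le L/16.$$

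There are $n_*\le n$, $k_*\in[k/2,k]$ and $d_*\in[ke^{L/2},p]$, not depending on $m$, such that the following holds. Any algorithm that $\eta$-recovers with probability $\pi$ can be converted efficiently into one that $(\eta/2)$-recovers in $\mathrm{Neg}(n_*,d_*,k_*,a/k_*)$ with probability at least $p^{-o(1)}\pi-p^{-\omega(1)}$.

*Proof.* We apply Lemma 6.2 repeatedly, with $B=W=1$ and $h=0$. Start from $k_0=k$, $p_0=p$ and $t_0=\bar\mu_0=\sqrt L/4$. Define

$$r_j=\lfloor ke^{-t_j}\rfloor,\qquad k_{j+1}=k_j-r_j,\qquad t_{j+1}=t_j^2,\qquad\bar\mu_{j+1}^2=8A_0Le^{-t_j},$$

$$\lambda_j=2^{-j}L/8,\qquad p_{j+1}=\lceil e^{-2\lambda_j}p_j\rceil.$$

Step $j$ uses $t_j$ and $\bar\mu_j$, and passes from $(p_j,k_j)$ to $(p_{j+1},k_{j+1})$. The variance parameter at level $j$ is $k_j+a$.

Stop after the first step with $t_j>\log k$. At that step $O$ is empty, so the new mean is zero and the input comes from Neg. The number $J$ of steps is $O(\log\log\log k)$.

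For large $L_1$ we have $\sum_jr_j\le\min(1/2,\eta^2/4)\,k$. Since $\sum_j2\lambda_j\le L/2$, we also have $e^{-2\lambda_j}p_j\ge ke^{L/2}$ for all $j$. Three kinds of failure must be bounded at step $j$.

*The new mean is too large.* By Lemma 6.2, with overwhelming probability its squared norm is at most $2nr_j/k_{j+1}^2\le\bar\mu_{j+1}^2$.

*Too few support coordinates are marked.* Put $q_j=\mathbb P(|Z|>t_j)\le2e^{-t_j^2/2}$. For $t_j\ge6$,

$$\mathbb P\big(\mathrm{Bin}(k_j,q_j)>r_j\big)\le\Big(\frac{ekq_j}{r_j+1}\Big)^{r_j+1}\le e^{-(r_j+1)t_j^2/4}.$$

Either $t_j\ge\frac12\log k$ or $r_j+1\ge\sqrt k$, so this is negligible.

*Too few other coordinates are marked.* Each is marked with probability at least $\exp(-\bar\mu_j^2/2-\bar\mu_jt_j-2q_j)$. We claim that this is at least $e^{-\lambda_j}$.

For $j=0$, the exponent has absolute value $3L/32+2q_0\le L/8$. For $j\ge1$, use $L\le16t_{j-1}^2$. The absolute value is then at most $C(A_0)\,t_{j-1}^3e^{-t_{j-1}/2}$, which is at most $2^{-j}\le\lambda_j$ for large $L_1$.

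We need $p_{j+1}-k_{j+1}$ marked coordinates outside the support. Their expected number exceeds this by at least

$$(e^{\lambda_j}-1)e^{-2\lambda_j}p_j-r_j-1\ge2^{-j-1}ke^{L/2}.$$

There are at most $ke^L$ trials. Hoeffding's inequality bounds the failure probability by $\exp(-2\cdot4^{-j-1}k)$, which is negligible for $j<J$.

Now compose (6.2) over the $J$ steps, conditioning at each step on the earlier choices of the simulator. The total factor is $O(1)^J=p^{o(1)}$, and the additive errors are negligible.

Restrict the output $v$ to the final $d_*=p_J$ coordinates. At most $\eta^2k/4$ support coordinates are lost, and they contribute at most $(\eta/2)\|v\|\sqrt k$ to the inner product. So $\eta$-recovery becomes $(\eta/2)$-recovery. ∎

*Completion of the proof of Theorem 3.1.* By (6.2) and (6.4), Section 6.4 gives an efficient algorithm that $(\eta/2)$-recovers in the binary experiment $\mathcal M(m',V')$. Its success probability is non-negligible on average over $y$ and the choices of the simulator, even on the event (6.3).

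Condition on these, apply Lemma 6.3 with $a=V'-k'$ and $\eta/2$ in place of $\eta$, and average. We obtain $(\eta/4)$-recovery in a model Neg whose noise parameter is at least $\nu/4$, or at least $\nu$ when $|G|\equiv1$. That model can be simulated from the one with exactly this value.

Its parameters satisfy $k_*\ge k/(4B)$, $\log(d_*/k_*)\ge L'/2\ge\gamma L/8$ and $n_*\le4A_0k_*\log(d_*/k_*)$. When $|G|\equiv1$ and $\nu\le1$, the constants $\omega$, $A_0$ and $L_0$ can be chosen independently of $\nu$. ∎

## Appendix A. Proofs of Theorem 3.2 and Corollary 3.3

### A.1 The lower bound

Fix $x'>x$ and put $u=u(x')>0$, so that $x'u^2\le\nu+\Psi(u)$. We may assume $\Psi(u)>0$. Suppose that, along a subsequence, an efficient estimator has risk at most $(1-3\eta^2)\Psi(u)k$, for a small $\eta>0$.

Let $I=\{i:|\beta_i|\le u\}$, let $k^-=|S\cap I|$, and put $\varpi=\mathbb P(|G|\le u)$. In probability, $k^-/k\to\varpi$ and $\|\beta_I\|^2/k\to\Psi(u)$. By Markov's inequality,

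$$\|\hat\beta_I-\beta_I\|^2\le(1-\eta^2)\|\beta_I\|^2$$

with probability at least $\eta^2-o(1)$. So there is a deterministic sequence $k^-\sim\varpi k$ such that, conditionally on this value, $\hat\beta_I$ $\eta$-recovers $\beta_I$ with probability at least $\eta^2/2$.

Let $G^-$ have the law of $G/u$ given $|G|\le u$, and put $p^-=p-k+k^-$. Fix a positive $\nu^-<\nu/(u^2\varpi)$ with

$$\varpi\big(\mathbb E(G^-)^2+\nu^-\big)>x.$$

This is possible because the left side tends to $(\Psi(u)+\nu)/u^2\ge x'$ as $\nu^-$ increases to its bound.

An instance of $\mathrm{Reg}(n,p^-,k^-,\nu^-,G^-)$ can be turned into the conditioned instance. Multiply the response by $u$ and add noise. Then add $k-k^-$ fresh columns with coefficients drawn from $G$ given $|G|>u$, and permute the columns.

Since $p^-/k^-\ge p/k$, condition (3.1) holds for this instance with some fixed $\gamma>0$. The constant $A$ in Theorem 3.1 does not depend on $\epsilon$. For small $\epsilon$, that theorem therefore contradicts Hypothesis N. Letting $\eta\to0$ and $x'\downarrow x$ proves the lower bound.

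### A.2 The upper bound

We use state evolution for approximate message passing [4, Theorem 1]. Let $\beta_0\sim(1-\epsilon)\delta_0+\epsilon\,\mathrm{Law}(G)$, and let $f_t$ be Lipschitz denoisers. For each fixed $t$, the mean square error of the corresponding efficient iterate converges almost surely to

$$e_t=\mathbb E\big(f_t(\beta_0+\tau_tZ)-\beta_0\big)^2,$$

where $\tau_{t+1}^2=\sigma_w^2+e_t/\delta$ and $\tau_0^2=\sigma_w^2+\mathbb E\beta_0^2/\delta$. Here $\sigma_w^2=\nu\epsilon/\delta$. Clipping the output to a bounded interval containing $0$ and the range of $G$ makes $e_t$ an asymptotic upper bound in expectation as well.

Fix $\gamma>0$. Put $L=\log(1/\epsilon)$ and $\lambda=(1+\gamma)\sqrt{2L}$. Take $f_t(y)=y\,\psi(|y|/(\lambda\tau_t))$, where $\psi$ is $0$ on $[0,1]$, is $1$ on $[1+\gamma,\infty)$, and is linear in between. Set $u_t=(1+2\gamma)\lambda\tau_t$.

The risk at $0$ is at most $\tau_t^2\,\mathbb E[Z^2\mathbf 1\{|Z|>\lambda\}]\le C_\gamma\epsilon\tau_t^2$. Since $f_t(y)$ lies between $0$ and $y$, the risk at any $g$ is at most $g^2+\tau_t^2$. If $|g|>u_t$, shrinkage occurs only when $\tau_t|Z|\ge\gamma|g|/(1+2\gamma)$. Chebyshev's inequality then bounds the risk by $C_\gamma\tau_t^2$. Therefore, with $K=(1+\gamma)^2(1+2\gamma)^2$,

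$$e_t/\epsilon\le\Psi(u_t)+C_\gamma u_t^2/L,\qquad xu_{t+1}^2/K=\nu+e_t/\epsilon.$$

For large $L$ the sequence $u_t$ is bounded. By right-continuity of $\Psi$, its upper limit is at most $u(x'')$, where $x''=x/K-C_\gamma/L$. Let $\epsilon\to0$ and then $\gamma\to0$, so that $x''\uparrow x$. Right-continuity gives $u(x'')\downarrow u(x)$ and $\Psi(u(x''))\to R(x)$. ∎

### A.3 Proof of Corollary 3.3

For (i), we may assume $\nu\le1$, because noise can be added. If the bound fails, Markov's inequality gives $\sqrt{\gamma/2}$-recovery with probability at least $\gamma/2$ along a subsequence. Since $M_1(\epsilon)\sim2\epsilon\log(1/\epsilon)$, condition (3.1) holds with $\gamma/2$ for small $\epsilon$. The constants in Theorem 3.1 and Hypothesis N are uniform in $\nu$, so we obtain a contradiction with $\epsilon_0$ independent of the noise.

The lower bound in (ii) is immediate from Theorem 3.1. For the upper bound, put $z=X^\top y/\|y\|$ and $L=\log(p/k)$. By Lemma 6.1(i), given $y$ and $\beta$, each $z_i$ is Gaussian with mean $\mu\beta_i$ and variance at most one. Here $\mu^2\ge(2+\gamma)L$ with high probability. Keep the signs of the entries with $z_i^2>(2+\gamma/2)L$, and set the others to zero. The expected number of errors is $o(k)$. ∎

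We also justify the remark after the corollary, for $G\equiv1$ and $n\gg k$. With high probability, $\|w\|^2\sim n\nu k$ and $\|y-X\mathbf 1_T\|^2\sim n(\nu k+|S\setminus T|)$ uniformly over $T\subset S$. Condition on $X_S$ and $w$. By a Chernoff bound, a $k$-set with $\tau k$ elements outside $S$ fits at least as well as $S$ with probability at most $\exp\{-\frac n2(\log(1+\tau/\nu)-o(1))\}$. There are $e^{\tau kL+O(k)}$ such sets, and $\log(1+\tau/\nu)\ge\tau\log(1+1/\nu)$. A union bound over $\tau$ bounded away from zero proves the remark.

## Appendix B. Proofs of Theorems 3.4 and 3.5

### B.1 Proof of Theorem 3.4

Consider $\mathrm{Neg}(n,d,k,\nu)$ in the range of the hypothesis, with $\nu\ge4$. It can be simulated from the same model in dimension $d_0=\min(d,\lfloor k^{3/2}\rfloor)$ by adding independent columns and permuting. Deleting the added coordinates from the output does not decrease a positive correlation. For small $\rho$ and large $d$, we have $d_0^{2/3}\le k\le\rho d_0$ and $n\le d_0/8$. So it suffices to generate the model in dimension $d_0$ from $Y$.

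Add to $Y$ an independent antisymmetric matrix with $N(0,1)$ entries above the diagonal, and divide by $\sqrt2$. The result is

$$Y'=\sqrt{d_0/8}\,uu^\top+\Xi',$$

where $\Xi'$ has i.i.d. $N(0,1)$ entries.

Draw independent standard Gaussian $n\times d_0$ matrices $X_1$ and $\Xi''$. With overwhelming probability, $\|X_1\|^2\le2d_0$. On this event put

$$X_2=\frac{X_1Y'+(2d_0I-X_1X_1^\top)^{1/2}\Xi''}{\sqrt{2d_0}}.$$

Given $X_1$ and $u$, this is $\frac14X_1uu^\top$ plus a standard Gaussian matrix. Up to negligible total variation, $(X_1-X_2)/\sqrt2$ therefore has i.i.d. centered Gaussian rows with covariance

$$\tfrac12\big[(I-\tfrac14uu^\top)^2+I\big]=I-\tfrac7{32}uu^\top.$$

This is Neg with noise parameter $25/7<4$, and that parameter can be increased to $\nu$. ∎

### B.2 Proof of Theorem 3.5

Discard observations so that $n=\lceil2(1-\gamma)(1+\nu)kL\rceil$. Rotate so that $y$ is a positive multiple of $e_1$, and let $z$ be the first row of the design. Its conditional mean is $\mu\mathbf 1_S$, where $\mu^2=(2+o(1))(1-\gamma)L$ in probability. Put

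$$T=\{i:z_i\ge\mu-L^{1/4}\},\qquad d=|T|,\qquad k'=|S\cap T|.$$

The expected fraction of $S$ outside $T$ is at most $\mathbb P(Z>L^{1/4})$. Given $y$, the count $d-k'$ is binomial with mean $k\exp\{\gamma L+O(L^{3/4})+o(L)\}$. So for large $L$, with probability at least $1/2$,

$$k'\ge\frac{1+\nu}{1+2\nu}\,k,\qquad\frac{\gamma L}2\le\log\frac d{k'}\le2\gamma L.$$

Given $S$, the other $n-1$ rows are independent of $z$. Restrict them to $T$ and order the columns at random. Given $d$ and $k'$, this is $\mathrm{Neg}(n-1,d,k',\nu')$, where $(1+\nu')k'=(1+\nu)k$ and hence $\nu'\in[\nu,2\nu]$. Moreover $n-1\ge kL\ge Ak'\log(d/k')$.

Guess $k'$, run the assumed algorithm, and extend its output by zeros. With non-negligible probability, the correlation with $\mathbf 1_S$ is at least $\eta\sqrt{k'/k}\ge\eta/2$. ∎

## Appendix C. Proof of Theorem 3.6

Take $n$ as large as allowed, so that $n=\Theta(k)$. Put $\ell=\lceil\sqrt k\rceil$, $\varsigma=\sigma/k$ and $r=\log p$. By a hybrid argument over the rows, it suffices to distinguish a uniform matrix $U\in[0,1)^{n\times p}$ from

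$$U=\Theta C/q+\mathcal E\bmod1,$$

where $\Theta\in\mathbb Z_q^{n\times\ell}$ is uniform and $\mathcal E$ has i.i.d. $N(0,\varsigma^2)$ entries.

*The test.* For each entry, draw $Y_{ji}\in U_{ji}+\mathbb Z$ with probabilities proportional to $e^{-Y_{ji}^2/(2r^2)}$. Put $X=Y/r$. Draw $\beta$ and $w$, and run the estimator on $(X,X\beta+w)$. Accept if it $\eta$-recovers $\beta$ and $\|X\beta\|\le2\sqrt{nk}$.

*Uniform input.* Let $\phi_r$ be the $N(0,r^2)$ density. Each $Y_{ji}$ has density $\phi_r(y)/\sum_{l\in\mathbb Z}\phi_r(y+l)$. By Poisson summation, the denominator is $1+O(e^{-2\pi^2r^2})$. So $X$ is within negligible total variation of a standard Gaussian matrix, and the test accepts with non-negligible probability.

*Structured input.* With overwhelming probability, $|\mathcal E_{ji}|\le r\varsigma$ for all $j,i$. Fix $\Theta,C,\mathcal E,X$ with this property. Since $\beta$ is an integer vector with $\|\beta\|_1=k$, the vector $X\beta$ is within $\sigma$, in the maximum norm, of the set

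$$\mathcal L=r^{-1}\{\Theta c/q+z:\ c\in\mathbb Z_q^\ell,\ z\in\mathbb Z^n\}.$$

If $\|X\beta\|\le2\sqrt{nk}$, the nearby point has norm at most $3\sqrt{nk}$. Comparing volumes, $\mathcal L$ has at most $q^\ell(17r\sqrt k)^n$ such points $\zeta$.

Put $\bar\phi(t)=\sup_{|e|\le\sigma}\phi_\sigma(t-e)$, whose integral is $1+2/\sqrt{2\pi}<2$. For every $\beta$ with $\|X\beta\|\le2\sqrt{nk}$, the density of $y$ is bounded by the same function

$$F(y)=\sum_\zeta\prod_j\bar\phi(y_j-\zeta_j),\qquad\int F\le q^\ell(34r\sqrt k)^n.$$

The acceptance probability is therefore at most

$$q^\ell(34r\sqrt k)^n\sup_{\|v\|=1}\mathbb P_\beta\big(\langle v,\beta\rangle\ge\eta\sqrt k\big).\tag{C.1}$$

Fix $0<\lambda<\eta$ and let $H=\{i:|v_i|>\lambda/\sqrt k\}$, so that $|H|\le k/\lambda^2$. Since

$$\langle v,\beta\rangle\le\lambda\sqrt k+\sqrt{|S\cap H|},$$

the event in (C.1) forces $|S\cap H|\ge(\eta-\lambda)^2k$. This has probability at most $2^k\big(k/(\lambda^2p)\big)^{(\eta-\lambda)^2k}$. The logarithm of (C.1) is thus at most

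$$\tfrac n2\log k-(\eta-\lambda)^2k\log(p/k)+o(k\log p).$$

For small fixed $\lambda$, the bound on $n$ makes this $-\Omega(k\log p)$. So the test accepts a structured input with negligible probability, and it is the required distinguisher. ∎

For the remark after the theorem, note that two distinct signals are at squared distance at least $2$. Under the Gaussian design, a given wrong signal fits at least as well as $\beta$ with probability at most $(1+1/(2\sigma^2))^{-n/2}$. There are at most $(2p)^k$ signals, so least squares over all of them succeeds when $n\ge2k/s$.
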